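\documentclass[a4paper,oneside]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fam}{\mathfrak{F}}
\newcommand{\atr}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\jk}{\langle k\rangle}
\newcommand{\av}[2]{\langle\!\langle #1\rangle\!\rangle_{#2}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Regularity and extensivity of the attractor for\\
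three-dimensional Rayleigh--B\'enard convection near onset}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the three-dimensional Boussinesq equations between rigid plates, at any
Prandtl number and at Rayleigh number $\mathrm{Ra}_c(1+\eps^2)^2$. The periodic
cell has arbitrary length and any width up to $\exp(c/\eps)$. For small $\eps$ we
prove that all suitable weak solutions become smooth and approach a regular global
attractor. If the width is at least $C/\eps$, the Hausdorff and fractal dimensions
of this attractor are comparable to $\eps$ times the area of the cell.
\end{abstract}

\medskip
\noindent
{\bf AMS (MOS) subject classification:}~~35B41, 35B65, 35Q35, 37L30, 76R10.

\section{Introduction}

A fluid layer heated from below is the standard example of a spatially extended
dissipative system. Since the work of Ruelle \cite{Ru}, such systems are expected
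to be \emph{extensive}: when the physical parameters are fixed, the dimension of
the attractor should be proportional to the volume. For convection this has been
observed in computations \cite{EMPE,PEFC}. A proof meets two obstacles. The
equations contain the three-dimensional Navier--Stokes system, so the
three-dimensional bounds of Foias, Manley and Temam \cite{FMT} apply only to
invariant sets which are \emph{assumed} to be regular. Moreover, the usual way of
obtaining regularity is to show that a global norm is small, and global norms grow
with the volume.

Accordingly, the known results on regular attractors concern a fixed cell, or
involve its size in a smallness condition. This is so for thin layers \cite{BS},
for large Prandtl number \cite{Wa}, and for the attractor which bifurcates at the
critical Rayleigh number \cite{MW}. Domains with one unbounded direction are better
understood. There, modulation theory gives global smooth solutions for small data,
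in a neighbourhood of the instability which depends on the cross-section
\cite{MS,Sch}, while weighted energy estimates give weak solutions of the
Navier--Stokes system for large data \cite{Ze07,Ze08}. These results do not give
regularity in layers which are much larger than the correlation length in both
horizontal directions. In such layers a whole circle of wave vectors is unstable.

In this paper we consider the Boussinesq equations
\begin{equation}\label{eq}
\begin{aligned}
 \sigma(\partial_t u+u\cdot\nabla u)-\Delta u+\nabla p&=\rho\,\theta e_3,
 \qquad \dive u=0,\\
 \partial_t\theta+u\cdot\nabla\theta-\Delta\theta&=\rho\,u_3,
\end{aligned}
\end{equation}
in $\Omega=(\RR/L\ZZ)\times(\RR/\ell\ZZ)\times(0,1)$, $1\le\ell\le L$, with $u=0$
and $\theta=0$ on both plates. Here $1/\sigma\in(0,\infty)$ is the Prandtl number,
$\rho^2$ is the Rayleigh number, and $\theta/\rho$ is the deviation of the
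temperature from the linear profile. We write
\[
 \rho=\rho_c(1+\eps^2),
\]
where $\rho_c^2=\mathrm{Ra}_c\approx1708$ marks the onset of convection. We prove
that there are $\eps_0,c_0>0$, depending only on $\sigma$, such that for
$\eps\le\eps_0$, $\ell\le\exp(c_0/\eps)$ and \emph{every} $L$, all suitable weak
solutions become smooth, whatever the size of their initial data. If also
$\ell\ge C_0/\eps$, the global attractor satisfies
\[
 c\,\eps L\ell\le\dim_H\atr\le\dim_F\atr\le C\,\eps L\ell .
\]
Thus extensivity holds, with no regularity assumption, at a fixed supercritical
Rayleigh number and on cells of arbitrarily large area. The dimension per unit
area has the exact order $(\mathrm{Ra}-\mathrm{Ra}_c)^{1/2}$. To our knowledge both
statements are new. For comparison, the correlation length is $1/\eps$, and the
natural bound for the total energy is small only if $L\ell\ll\eps^{-2}$. We do not
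treat the limit in which both $L$ and $\ell$ tend to infinity at fixed $\eps$; see
Remark~\ref{rem-width}.

The proof transfers a bound on the mean energy from the whole cell to smaller and
smaller regions. The bound itself comes from the background method of Doering and
Constantin \cite{DC}, which we localize with weights. The flux of energy is too
large to be estimated directly, but its leading part vanishes because of the
symmetry of the critical modes about the midplane. This allows us to halve the
scale repeatedly, down to $1/\eps$. At that scale the energy is bounded but not
small. A second argument, based on the concentration of the spectrum near a circle,
shows that this energy cannot gather in a region of unit size. Local regularity
theory then applies.

The paper is organized as follows. Section~\ref{sec-fun} contains the weighted
spaces and the linear theory, including a representation of the pressure. Weak
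solutions and the weighted energy inequality are the subject of
Section~\ref{sec-en}. In Section~\ref{sec-att} we prove eventual regularity and
construct the attractor. Its dimension is estimated in Section~\ref{sec-dim}.

\section{Functional setting}\label{sec-fun}

We introduce weights in Section~\ref{sec21} and the seminorms used for large times
in Section~\ref{sec22}. The critical modes are described in Section~\ref{sec23},
and Section~\ref{sec24} deals with the pressure.

The constants $c,C$, and those implicit in $\lesssim$, depend only on $\sigma$. In
particular they are independent of $\eps$, $L$, $\ell$, the solution, and the scale
of the weights. Points of the layer $S=\RR^2\times(0,1)$ are written $(x,z)$, and
the subscript $h$ denotes horizontal components or derivatives. \emph{Even} and
\emph{odd} always refer to $z\mapsto1-z$. Functions on $\Omega$ are identified with
periodic functions on $S$. We write $\|\cdot\|$ for the $L^2$ norm on $S$, $\RR^2$
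or $(0,1)$, and $\|\cdot\|_\Omega$ for the $L^2$ norm on $\Omega$. The phase space
$H$ consists of the pairs $U=(u,\theta)\in L^2(\Omega)^4$ with $\dive u=0$ and
$u_3=0$ on the plates, normed by
$\|U\|_H^2=\sigma\|u\|_\Omega^2+\|\theta\|_\Omega^2$.

\subsection{Weighted spaces}\label{sec21}

For $R\ge1$ put
\[
 \psi_R(x)=\big(1+|x|^2/R^2\big)^{-1},\qquad \phi_R=\psi_R^2 .
\]
These weights increase with $R$, each derivative gains a factor $1/R$, and
\begin{equation}\label{transl}
 \psi_R(x)^2\lesssim\sum_{j\in\ZZ^2}(1+|j|)^{-4}\phi_R(x-Rj)^2 .
\end{equation}
Let $\|\cdot\|_{q,r}$ be the norm of $L^q(\RR^2;L^r(0,1))$. For $f\in H^1_0(S)$,
\begin{equation}\label{mixed}
\begin{gathered}
 \|f\|_{2,\infty}+\|f\|_{4,2}\lesssim\|f\|^{1/2}\|\nabla f\|^{1/2},\qquad
 \|f\|_{4,\infty}\lesssim\|\nabla f\|,\\
 \|f\|_{12/5,\infty}\lesssim\|f\|^{1/3}\|\nabla f\|^{2/3},\qquad
 \|f\|_{3,4}^2\lesssim\|f\|^{5/6}\|\nabla f\|^{7/6}.
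\end{gathered}
\end{equation}
The first line follows from
$\sup_z|f|^q\le q\int_0^1|f|^{q-1}|\partial_zf|\,dz$ with $q=2,4$, from the
embedding $H^1\subset L^6$, and from Ladyzhenskaya's inequality for
$x\mapsto\|f(x,\cdot)\|$. The second line follows by interpolation, since
$\|f\|_{3,4}^2\le\|f\|_{4,2}\|f\|_{12/5,\infty}$.

All Fourier multipliers act in $x$. Let $X,Y$ be Hilbert spaces and
$\jk=(1+|k|^2)^{1/2}$. A smooth symbol $\mm:\RR^2\to\mathcal L(X,Y)$ has
\emph{order} $-s$ if $\|\partial^\alpha\mm(k)\|\le C_\alpha\jk^{-s-|\alpha|}$ for
all $\alpha$.

\begin{lemma}\label{le-mult}
Let $\omega$ be $\psi_R$ or $\phi_R$, let $\mm$ have order $-s$, and let
$1<q\le r<\infty$ with $1/q-1/r\le s/2$. Then
\[
 \|\omega\,\mm(D)f\|_{L^r(\RR^2;Y)}
 +R\,\|\omega\,\mm(D)f-\mm(D)(\omega f)\|_{L^r(\RR^2;Y)}
 \le C\|\omega f\|_{L^q(\RR^2;X)},
\]
where $C$ depends only on $q,r,s$ and finitely many $C_\alpha$. For symbols
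supported in a fixed ball, all $1\le q\le r\le\infty$ are allowed.
\end{lemma}

\begin{proof}
Without weights, boundedness follows from Mikhlin's theorem for Hilbert space
valued functions and Sobolev's embedding, or from Young's inequality when the
support is compact. Since $1/\omega$ is a polynomial, Leibniz's formula gives the
finite sum
\[
 \omega\,\mm(D)f=\sum_\alpha\frac{(-i)^{|\alpha|}}{\alpha!}\,
 \omega\,\partial^\alpha(1/\omega)\,(\partial^\alpha\mm)(D)(\omega f).
\]
It remains to note that $\omega|\partial^\alpha(1/\omega)|\lesssim R^{-|\alpha|}$.
\end{proof}

\subsection{Parabolic uniformly local seminorms}\label{sec22}

Let $\fam$ be a family of solutions which is invariant under horizontal
translations, and let $f=f_U(t)\ge0$ be a quantity depending on $U\in\fam$. For
$T\ge1$ we set
\[
 \av{f}{\infty}=\limsup_{t\to\infty}\,\sup_{U\in\fam}f_U(t),\qquad
 \av{f}{T}=\limsup_{t\to\infty}\,\sup_{U\in\fam}\int_{t-T}^tf_U(s)\,ds .
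\]
The supremum over $\fam$ contains a supremum over the centre of the weight. It is
taken after the integration in time, as in the parabolic uniformly local spaces of
Grasselli, Pra\v z\'ak and Schimperna \cite{GPS}. By \eqref{transl}, a bound in
these seminorms for a squared $L^2$ norm with weight $\phi_R$ implies the same
bound, up to a constant, with weight $\psi_R$.

The pressure will have a short memory, described by
\[
 K_0(t)=t^{-3/4}e^{-t/\sigma},\qquad
 (K_0*f)(t)=\int_1^tK_0(t-s)f(s)\,ds,\qquad Kf=f+K_0*f .
\]
All convolutions in time start at $t=1$. Call $f$ \emph{tame} if
$\int_t^{t+1}f_U$ is bounded for $t\ge1$ and $U\in\fam$. Then
\begin{equation}\label{conv}
 \av{Kf}{T}\lesssim\av{f}{T},\qquad
 \av{(Kf)^2}{T}\lesssim\av{f^2}{T},\qquad
 \av{(K_0*f)^{3/2}}{1}^{2/3}\lesssim\av{f^{6/5}}{1}^{5/6},
\end{equation}
provided that $f$, $f^2$, $f^{6/5}$, respectively, is tame. Indeed, the part
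$s\le t/2$ of the convolution tends to zero uniformly. To the other part we apply
Young's inequality, using $\sum_{j\ge0}\|K_0\|_{L^{6/5}(j,j+1)}<\infty$. The bound
in the definition of tameness does not enter \eqref{conv}.

\subsection{The critical modes}\label{sec23}

For $Y=(y,\eta)\in H^1_0(S)^4$ let
\[
 Q_\rho(Y)=\int\big(|\nabla Y|^2-2\rho\,y_3\eta\big).
\]
The linear part of \eqref{eq} is self-adjoint in $H$, with quadratic form
$-Q_\rho$. Thus $\rho_c$ is the largest $\rho$ such that $Q_\rho\ge0$ whenever
$\dive y=0$. We write $Q=Q_{\rho_c}$. We need to know that the neutral curve has a
unique, nondegenerate minimum. This is familiar from computations \cite{Ch}; we
include a proof.

Fix $k\ne0$ and put $M=|k|^2-\partial_z^2$. Inverses and square roots of $M$ are
taken with Dirichlet conditions. Consider a solenoidal mode
$e^{ik\cdot x}\hat Y(z)$. Then $w=\hat y_3\in H^2_0(0,1)$, and the component of
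$\hat y_h$ along $k$ is $iw'/|k|$. Let $\hat y^\perp$ be the other horizontal
component, and write $w=\sum_{j\ge1}w_j\sqrt2\sin j\pi z$. On this mode
\begin{equation}\label{Qk}
 Q_\rho=\|M^{1/2}\hat y^\perp\|^2+\|M^{1/2}(\hat\eta-\rho M^{-1}w)\|^2
 +\frac{\pi^4}{|k|^2}\sum_{j\ge1}g_j|w_j|^2,
\end{equation}
where
\[
 \xi=|k|^2/\pi^2,\qquad r=\rho^2/\pi^4,\qquad d_j=j^2+\xi,\qquad
 g_j=d_j^2-r\xi/d_j .
\]
Assume $r\le24$. Since $\xi/(4+\xi)^3\le1/108$, we have
$\frac79d_j^2\le g_j\le d_j^2$ for $j\ge2$. Let $\sum'$ run over odd $j\ge3$, and
put
\[
 B={\sum}'\frac{j^2}{g_j},\qquad
 f(\xi,r)=(1+\xi)^3-r\xi+\frac{1+\xi}{B},\qquad
 w^\xi=\sqrt2\Big(\sin\pi z-{\sum}'\frac{j\sin j\pi z}{g_jB}\Big).
\]
The function $w^\xi$ is even and belongs to $H^2_0(0,1)$. The conditions
$w'(0)=w'(1)=0$ imply $w_1=-\sum'jw_j$, and expanding the squares gives
\begin{equation}\label{square}
 \sum_{j\ge1}g_j|w_j|^2=\frac{f(\xi,r)}{1+\xi}|w_1|^2
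 +\sum_{j\ge2}g_j|w_j-w_1w_j^\xi|^2 .
\end{equation}

\begin{lemma}\label{le-neutral}
We have $r_c:=\rho_c^2/\pi^4<24$, and there is $\xi_c>0$ such that
$f(\xi_c,r_c)=0$ and $f(\xi,r_c)\ge2(\xi-\xi_c)^2$ for all $\xi\ge0$.
\end{lemma}

\begin{proof}
By \eqref{Qk} and \eqref{square}, $Q_\rho\ge0$ on solenoidal fields exactly when
$f(\cdot,r)\ge0$. The function $f$ is continuous, and it is strictly decreasing in
$r$ when $\xi>0$. It is positive for $r=0$, for $\xi=0$, and for large $\xi$. At
$\xi=1$ we have $B\ge9/100+25/676>1/8$, so $f(1,24)<0$. Hence $r_c<24$, and
$f(\cdot,r_c)$ attains the minimum value $0$ at some $\xi_c>0$.

It remains to show that $f''\ge4$, where primes denote derivatives in $\xi$. For
$j\ge3$ we have $g_j'=2d_j-rj^2/d_j^2\in(0,2d_j]$ and $g_j''>0$. Therefore
$B'\le0$ and
\[
 (1/g_j)''\le2(g_j')^2/g_j^3\le14/(d_3^2g_j).
\]
Since $B\ge9/d_3^2$, we get $(1/B)''\ge-B''/B^2\ge-14/9$. Thus
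$f''\ge(1+\xi)(6-14/9)\ge4$.
\end{proof}

Put $\kappa=\pi\sqrt{\xi_c}$ and $\Lambda=\Delta_h+\kappa^2$. The null mode of $Q$
at $|k|=\kappa$ provides a multiple $W$ of $w^{\xi_c}$ and a function
$\Theta\in H^1_0(0,1)$ with
\[
 (\kappa^2-\partial_z^2)^2W=\rho_c\kappa^2\Theta,\qquad
 (\kappa^2-\partial_z^2)\Theta=\rho_cW,\qquad \int_0^1\Theta^2\,dz=1 .
\]
Both functions are real, even and analytic on $[0,1]$, and $\int_0^1W\Theta\,dz>0$.
Fix a radial $\chi\in C_c^\infty(\RR^2)$ equal to $1$ near the circle $|k|=\kappa$.
We define the amplitude of $Y=(y,\eta)$, and its critical and stable parts, by
\begin{gather*}
 a[Y]=\chi(D)\int_0^1\eta\,\Theta\,dz,\qquad
 \cC a=\big(\kappa^{-2}W'\nabla_ha,\ -\kappa^{-2}W\Delta_ha,\ \Theta a\big),\\
 Y^c=(y^c,\eta^c)=\cC a[Y],\qquad Y^s=(y^s,\eta^s)=Y-Y^c .
\end{gather*}
Note that $\dive y^c=0$. We shall often use that
\begin{equation}\label{parity}
 \text{$y_h^c$ is odd,\quad $y_3^c$ and $\eta^c$ are even,\quad
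 and the operator $y^c\cdot\nabla$ reverses parity.}
\end{equation}
With $P=\kappa^{-2}W'''-W'$ and $a=a[Y]$, the equations for $W$ and $\Theta$ give
\begin{equation}\label{resid}
 -\Delta Y^c-\rho_c(\eta^ce_3,y_3^c)+(\nabla(Pa),0)=\cR\Lambda a .
\end{equation}
Here $\cR$ is a differential operator in $x$ whose coefficients are smooth
functions of $z$. Its horizontal component is $-\kappa^{-2}W'\nabla_h$, which is
odd. Finally, let
\[
 N(Y)^2=\|\nabla Y^s\|^2+\|\Lambda a[Y]\|^2,
\]
and let $N_\Omega(Y)$ be the same quantity computed on $\Omega$.

\begin{lemma}\label{le-coer}
For every $Y\in H^1_0(S)^4$, solenoidal or not,
\[
 cN(Y)^2\le Q(Y)-2\big(Pa[Y],\dive y\big)+C\|\dive y\|^2 .
\]
The same inequality holds on $\Omega$.
\end{lemma}

\begin{proof}
We argue for each wave vector $k$. Put $\tilde Q(Y)=Q(Y)-2(Pa[Y],\dive y)$. On one
mode, $\|Y\|\le\|\nabla Y\|/|k|$ and
$\|y_3\|\le\|\partial_zy_3\|\le\|\dive y\|+|k|\|y_h\|$. So, if $|k|$ is large or
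small, $\tilde Q(Y)\ge\frac12\|\nabla Y\|^2-C\|\dive y\|^2$. This suffices, as
$N(Y)\lesssim\|\nabla Y\|$. We may therefore assume that $k$ lies in a fixed
annulus.

Suppose first that $\dive y=0$. The solenoidal mode with $w=w^\xi$,
$\hat y^\perp=0$ and $\hat\eta=\rho_cM^{-1}w^\xi$ is a Lipschitz function of $k$
with values in $H^1(0,1)^4$. For $|k|=\kappa$ it is a fixed multiple of the symbol
$\cC(k)$. By \eqref{Qk}, \eqref{square} and Lemma~\ref{le-neutral}, a fixed
multiple $\beta$ of $w_1$ thus satisfies
\[
 \|\hat Y-\beta\,\cC(k)\|_{H^1(0,1)}^2+(|k|^2-\kappa^2)^2|\beta|^2\lesssim Q(Y).
\]
Hence $|\hat a-\beta|\le|1-\chi(k)||\beta|+CQ(Y)^{1/2}\lesssim Q(Y)^{1/2}$, and
$N(Y)^2\lesssim Q(Y)$ follows.

In general, let $d(z)$ be the Fourier coefficient of $\dive y$, let
$\bar d=\int_0^1d\,dz$, and put $h=6z(1-z)$. The mode $b$ with
$\hat b_h=-ik\bar dh/|k|^2$ and $\hat b_3=\int_0^z(d-\bar dh)$ vanishes on the
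plates and satisfies $\dive b=\dive y$, $\|\nabla b\|\lesssim\|\dive y\|$. The
field $Y'=Y-(b,0)$ is solenoidal and has the same amplitude as $Y$. By
\eqref{resid},
\[
 \tilde Q(Y)=Q(Y^c)+2(\cR\Lambda a,Y^s)+Q(Y^s).
\]
So $|\tilde Q(Y)-Q(Y')|\lesssim(N(Y')+\|\nabla b\|)\|\nabla b\|$, and we conclude
by Young's inequality.
\end{proof}

The next bounds say that a function with spectrum near the critical circle is
spread out. The second one is of Agmon--H\"ormander type \cite{AH}.

\begin{lemma}\label{le-agmon}
For $g\in H^2(\RR^2)$ and $R\ge1$,
\[
 \|g\|_{L^\infty}^2\lesssim\|g\|\|\Lambda g\|,\qquad
 \|\psi_Rg\|^2\lesssim R\,\|g\|\|\Lambda g\| .
\]
\end{lemma}

\begin{proof}
Let $s=\|\Lambda g\|/\|g\|$ and $q(k)=(|k|^2-\kappa^2)^2+s^2$. Then
$\int_{\RR^2}dk/q\le\pi^2/s$, and the Cauchy--Schwarz inequality gives the first
bound. Similarly $\int_{|k_1|\ge|k_2|}dk_1/q\lesssim1/s$, uniformly in $k_2$. So
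the part $g_1$ of $g$ with spectrum in $\{|k_1|\ge|k_2|\}$ satisfies
$\sup_{x_1}\int|g_1|^2dx_2\lesssim\|g\|\|\Lambda g\|$. We integrate this against
$\psi_R(x_1,0)^2$, and treat $g-g_1$ by exchanging the variables.
\end{proof}

\subsection{Auxiliary results on the pressure}\label{sec24}

Fix radial $\chi_0,\chi_1\in C_c^\infty(\RR^2)$ such that $\chi_0=1$ for $|k|\le1$,
$\chi_0=0$ for $|k|\ge2$, and $\chi_1=1$ for $|k|\le2$. For a periodic field
$G:\RR^2\to\RR^2$ put
\[
 \cT G=\chi_0(D)\Delta_h^{-1}\dive_hG .
\]
This operator carries the long-range part of the pressure.

\begin{lemma}\label{le-press}
Let $(v,\varpi)$ be a periodic weak solution of
\[
 \sigma\partial_tv-\Delta v+\nabla\varpi=F,\qquad \dive v=0\qquad(t>1),
\]
with $v=0$ on the plates and at $t=1$. Assume that $\|\phi_1F\|_{1,2}$ is locally
integrable in time. Then, up to a function of time,
\begin{equation}\label{repr}
 \varpi=\Pi_0(D)F+\Pi(D)*F+\cT G,\qquad
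 G=\chi_1(D)\int_0^1F_h\,dz+\Gamma(D)*F_h .
\end{equation}
The symbols are independent of $L$ and $\ell$, and have the following properties.
\begin{enumerate}
\item[\rm(i)] $\Pi_0(k)$ and $\Pi(k,t)$ map $L^2(0,1)^3$ to $L^2(0,1)$. The symbol
$\Pi_0$ has order $-1$, and $\Pi(\cdot,t)/K_0(t)$ has order $-1/2$ uniformly in
$t$. On tensor fields vanishing on the plates, $\Pi_0(D)\dive$ has order $0$.
\item[\rm(ii)] $\Gamma(k,t)$ is a linear functional on $L^2(0,1)$, applied to each
component. It is supported in $\supp\chi_1$, and $\Gamma(\cdot,t)/K_0(t)$ has order
$0$ uniformly in $t$.
\item[\rm(iii)] $G$ depends only on the even part of $F_h$. If $F_h$ is even and
$F_3$ is odd, then $\Pi_0(D)F$ and $\Pi(D)*F$ are even.
\end{enumerate}
\end{lemma}

\begin{proof}
STEP 1. Let $\mu=|k|^2$, $M=\mu-\partial_z^2$ and $|\arg(\lambda+1)|\le3\pi/4$.
Consider
\begin{equation}\label{resolv}
 (\lambda+M)Mw=\jk f_0+f_1',\qquad w\in H^2_0(0,1),
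\end{equation}
with $\|f_0\|+\|f_1\|\le1$. Put $h^2=|\lambda|+\jk^2$. We have
$\|Mw\|^2\ge(\pi^2+\mu)\|M^{1/2}w\|^2$. Testing with $\bar w$, we obtain unique
solvability and
\[
 h^2\big(\|w'\|+\jk\|w\|\big)+h\|w''\|\lesssim1 .
\]
The function $y=w'''-(\lambda+2\mu)w'-f_1$ satisfies
$y'=\jk f_0-(\lambda+\mu)\mu w$, so $\|y'\|\lesssim\jk$. Divide $(0,1)$ into
intervals of length comparable to $1/\jk$. On each of them, compare $y$ with its
average against a bump function, and integrate the term $w'''$ by parts in that
average. This gives
\[
 \|y\|\lesssim\jk^{-1}\|y'\|+\jk\|w''\|+\|(\lambda+2\mu)w'+f_1\|\lesssim1 .
\]
Hence $\|w'''\|\lesssim1$, and
\begin{equation}\label{trace}
 |w''(0)|+|w''(1)|\lesssim\|w''\|^{1/2}\|w''\|_{H^1}^{1/2}
 \lesssim(1+|\lambda|)^{-1/4}.
\end{equation}
Now differentiate in $\mu$, keeping the right-hand side of \eqref{resolv} fixed.
The first two derivatives of $(\lambda+M)M$ are $\lambda+2M$ and $2$. The functions
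$(\lambda+2M)w=(\lambda+2\mu)w-(2w')'$ and $2w$ are right-hand sides of the form
\eqref{resolv}, with data of size $O(\jk^{-2})$ and $O(\jk^{-4})$. By induction,
each derivative in $\mu$ gains a factor $\jk^{-2}$ in \eqref{trace}.

We invert the Laplace transform along the boundary of the sector. It follows that
the solution of $(\sigma\partial_t+M)Mw=f_0+f_1'$ in $H^2_0(0,1)$, with zero
initial value, satisfies
\[
 \big(w''(0),w''(1)\big)=\Gamma_0*f_0+\Gamma_1*f_1,
\]
where $\Gamma_0/K_0$ has order $-1$ and $\Gamma_1/K_0$ has order $0$, uniformly in
time.

\smallskip\noindent
STEP 2. We work with one Fourier coefficient. By density and uniqueness for the
linear problem, we may assume that $\hat F$ is smooth and vanishes near $t=1$.
Eliminating the pressure gives
$(\sigma\partial_t+M)M\hat v_3=|k|^2\hat F_3+ik\cdot\hat F_h'$, with
$\hat v_3\in H^2_0(0,1)$. Therefore
\[
 (\beta_0,\beta_1):=\big(\hat v_3''(0),\hat v_3''(1)\big)
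 =|k|^2\,\Gamma_0*\hat F_3+\Gamma_1*(ik\cdot\hat F_h).
\]
Test the Stokes system with $\nabla(e^{-ik\cdot x}\cos j\pi z)$, $j\ge0$. The time
derivative drops out. The coefficients
$\varpi_j=\int_0^1\hat\varpi\cos j\pi z\,dz$ satisfy
\[
 (|k|^2+j^2\pi^2)\varpi_j
 =-\int_0^1\big(ik\cdot\hat F_h\cos j\pi z+j\pi\hat F_3\sin j\pi z\big)dz
 +(-1)^j\beta_1-\beta_0 .
\]
Consider first $(\varpi_j)_{j\ge1}$ and $(1-\chi_0)\varpi_0$. The integral defines
$\Pi_0$, which has order $-1$. If $F$ is the divergence of a tensor vanishing on
the plates, an integration by parts in $z$ gives order $0$. The square summable
sequence $((|k|^2+j^2\pi^2)^{-1})_{j\ge1}$ is a symbol of order $-3/2$, so the
boundary terms have order $-1/2$.

Let $[\Gamma_i]$ be the second component of $\Gamma_i$ minus the first. The
remaining piece is
\[
 \chi_0\varpi_0=\chi_0[\Gamma_0]*\hat F_3
 -\chi_0\frac{ik}{|k|^2}\cdot\Big(\int_0^1\hat F_h\,dz-[\Gamma_1]*\hat F_h\Big).
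\]
We include its first term in $\Pi$ and set $\Gamma=-\chi_1[\Gamma_1]$. For (iii),
observe that an odd $F_h$ contributes equally to $\beta_0$ and $\beta_1$. If $F_h$
is even and $F_3$ is odd, then $\beta_1=-\beta_0$, and all terms with odd $j$
vanish.
\end{proof}

Let $J=\lceil\log_2\ell\rceil$. We denote by $\cS_R$ the list of the $J+2$ scales
\[
 \max\{R,2^j\}\quad(0\le j\le J),\qquad \max\{R,L\},
\]
counted with repetitions.

\begin{lemma}\label{le-T}
For periodic $G$ and $R\ge1$ there is a constant $c_G$ such that
\[
 \big\|(1+|x|/R)^{-7}(\cT G-c_G)\big\|\lesssim
 R^2\sum_{s\in\cS_R}s^{-2}\|\phi_sG\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Write $|G|_s=s^{-2}\|\phi_sG\|_{L^1}$ and $\cT=\sum_{j=0}^J\cT_j$. Here the cutoff
$\chi_0(k)$ is replaced by $\chi_0(2^jk)-\chi_0(2^{j+1}k)$ for $j<J$, and by
$\chi_0(2^Jk)$ for $j=J$.

Let $j<J$ and $r=2^j$. The kernel of $\cT_j$ is $r^{-1}\zeta(x/r)$ for a fixed
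Schwartz function $\zeta$, so its $L^2$ norm is independent of $r$. If $r\le R$,
we use $\phi_R(x)\lesssim\phi_R(y)(1+|x-y|/r)^4$ and Young's inequality to get
$\|\phi_R\cT_jG\|\lesssim R^2|G|_R$. If $r>R$, then
$|\nabla\cT_jG(x)|\lesssim(1+|x|/r)^4|G|_r$, whence
\begin{equation}\label{far}
 |\cT_jG(x)-\cT_jG(0)|\lesssim R\,(1+|x|/R)^5|G|_r .
\end{equation}
The weighted norm of the right-hand side is $O(R^2|G|_r)$.

Since $2^{1-J}<2\pi/\ell$, the last piece depends on $x_1$ only, and
$\partial_1\cT_JG=\chi_0(2^JD)G_1-\bar G_1$. The mean value $\bar G_1$ is
$O(|G|_{\max\{R,L\}})$. If $2^J>R$, we estimate $\chi_0(2^JD)G_1$ pointwise as
above. If $2^J\le R$, averaging over $|y_2|\le R$ gives
\[
 \int_{|y_1|\le|x_1|}|\chi_0(2^JD)G_1|\,dy_1
 \lesssim R^{-1}(1+|x|/R)^4\|\phi_RG\|_{L^1}.
\]
In both cases \eqref{far} holds for $j=J$, with
$|G|_{\max\{R,2^J\}}+|G|_{\max\{R,L\}}$ in place of $|G|_r$.
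\end{proof}

\section{Weak solutions and energy estimates}\label{sec-en}

We use the customary notion of suitable weak solution up to the boundary, as in
\cite{CKN,Se,GKT}.

\begin{definition}
A \emph{solution} is a weakly continuous function $U=(u,\theta):[0,\infty)\to H$,
strongly continuous at $t=0$ and belonging to $L^2(0,T;H^1_0(\Omega)^4)$ for all
$T$, together with a periodic pressure $p$, such that:
\begin{enumerate}
\item[(i)] $\partial_tu,\nabla^2u,p,\nabla p\in
L^{3/2}_{\rm loc}(0,\infty;L^{9/8}(\Omega))$, and \eqref{eq} holds in the sense of
distributions;
\item[(ii)] the inequalities
\begin{align*}
 \partial_t\tfrac\sigma2|u|^2+\dive\big((\tfrac\sigma2|u|^2+p)u\big)
 -\tfrac12\Delta|u|^2+|\nabla u|^2&\le\rho\,\theta u_3,\\
 \partial_t\tfrac12\theta^2+\dive\big(\tfrac12\theta^2u\big)
 -\tfrac12\Delta\theta^2+|\nabla\theta|^2&\le\rho\,\theta u_3
\end{align*}
hold against all nonnegative test functions in
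$C_c^\infty(\overline\Omega\times(0,\infty))$.
\end{enumerate}
\end{definition}

Such solutions exist for every initial value in $H$, by the usual construction.
One smooths the advecting velocity, bounds the pressure by maximal regularity for
the Stokes system \cite{GS}, and passes to the limit as in \cite{CKN}. They satisfy
the global energy inequality, and hence weak-strong uniqueness.

For $B>0$ let $\fam=\fam_B$ be the family of all solutions with $\|U(0)\|_H\le B$.
For $U\in\fam$ we write $a=a[U]$ and
\[
 m_R=\|\psi_RU\|,\qquad
 n_R^2=\|\psi_R\nabla U^s\|^2+\|\psi_R\Lambda a\|^2,\qquad
 \nu_R=n_R+m_R/R .
\]
The index $R$ is omitted when it is fixed. By Lemma~\ref{le-mult}, for
$|\alpha|\le3$,
\begin{equation}\label{ampl}
 \|\psi\,\partial^\alpha a\|+\|\psi\,\partial^\alpha a\|_{L^\infty}\lesssim m,
 \qquad \|\Lambda(\psi\,\partial^\alpha a)\|\lesssim\nu .
\end{equation}
With Lemma~\ref{le-agmon} and Poincar\'e's inequality in $z$, this gives, for
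$j=0,1$,
\begin{equation}\label{basic}
\begin{gathered}
 \|\psi\nabla^jU^c\|_{2,\infty}\lesssim m,\qquad
 \|\psi\nabla^jU^c\|_{L^\infty}\lesssim\min\{m,(m\nu)^{1/2}\},\\
 \|\psi U^s\|\lesssim\min\{m,n\},\qquad \|\nabla(\psi U^s)\|\lesssim n .
\end{gathered}
\end{equation}

We now choose a background temperature, in the manner of \cite{DC}. Fix a smooth
even function $b\ge0$ with $\int_0^1b\,dz=1$, supported within distance
$1/(4\rho_c)$ of the plates, and let
\[
 \tau(z)=4\rho_c\eps^2\int_0^z(1-b).
\]
Then $\tau$ is odd and vanishes on the plates. For $Y\in H^1_0$ we have
$|\int by_3\eta|\le\|\nabla Y\|^2/(8\rho_c)$. Since
$2\rho-\tau'=2\rho_c(1-\eps^2)+4\rho_c\eps^2b$, it follows that
\begin{equation}\label{backgr}
 \|\nabla Y\|^2-\int(2\rho-\tau')y_3\eta
 \ge(1-\eps^2)Q(Y)+\tfrac12\eps^2\|\nabla Y\|^2 .
\end{equation}
The corresponding energies are
\[
 E_\Omega=\frac12\int_\Omega\big(\sigma|u|^2+(\theta-\tau)^2\big),\qquad
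 E_R=\frac12\int_S\phi_R^2\big(\sigma|u|^2+(\theta-\tau)^2\big).
\]

\begin{theorem}\label{th-energy}
Let $\eps$ be small. Every $U\in\fam$ satisfies, in the sense of distributions,
\begin{equation}\label{global}
 E_\Omega'+c\big(N_\Omega(U)^2+\eps^2E_\Omega\big)\le C\eps^4|\Omega|
 \qquad(t>0)
\end{equation}
and, for every $R\ge1$,
\begin{equation}\label{local}
 E_R'+c\big(\|\phi_R\nabla U^s\|^2+\|\phi_R\Lambda a\|^2+\eps^2E_R\big)
 \le C\big(\eps^4R^2+R^{-2}m^2+\Phi_R\big)+o(1)\qquad(t>3).
\end{equation}
Here
\begin{align*}
 \Phi_R={}&R^{-1}\Big[n\,K\big(m^{3/2}\nu^{1/2}\big)
 +m\,K\big(n+\eps^2m+m^{1/2}\nu^{3/2}+n^2\big)\Big]\\
 &+R\sum_{s\in\cS_R}s^{-2}\Big[n\,K(m_sn_s)+m\,K(n_s^2)\Big].
\end{align*}
The term $o(1)$ is bounded and tends to zero as $t\to\infty$, uniformly in
$U\in\fam$, for fixed $\eps$, $\Omega$, $R$ and $B$.
\end{theorem}

\begin{remark}
By \eqref{global}, $m_s$ is bounded and $n_s^2$ is tame for each $s$. This
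justifies every use of \eqref{conv} below. By weak continuity, the upper bounds for
the energies which follow from Theorem~\ref{th-energy} hold at all times.
\end{remark}

\begin{proof}
STEP 1: \emph{the quadratic terms.} Test the two local energy inequalities with
the periodization of $\phi^2$, and subtract the temperature equation tested with
that of $\phi^2\tau$. Put $Y=\phi U$, so that $\dive y=u\cdot\nabla\phi$. We use
the identity
\[
 \int\phi^2|\nabla U|^2-\frac12\int|U|^2\Delta\phi^2
 =\|\nabla Y\|^2-\int|\nabla\phi|^2|U|^2 .
\]
The result is
\begin{multline}\label{ident}
 E_R'+\|\nabla Y\|^2-\int(2\rho-\tau')y_3\eta-2(\phi Pa,\dive y)\\
 \le\int|\nabla\phi|^2|U|^2-\int\tau\theta\,u\cdot\nabla\phi^2
 -\int\big(\theta\Delta(\phi^2\tau)+\rho\phi^2\tau u_3\big)+I_1+I_2,
\end{multline}
where
\[
 I_1=\frac12\int(\sigma|u|^2+\theta^2)\,u\cdot\nabla\phi^2,\qquad
 I_2=\int(p-Pa)\,u\cdot\nabla\phi^2 .
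\]
By the commutator estimate in Lemma~\ref{le-mult}, each of
\[
 \dive y,\qquad a[Y]-\phi a,\qquad \Lambda a[Y]-\phi\Lambda a,\qquad
 \nabla Y^s-\phi\nabla U^s
\]
has norm $O(\|Y\|/R)$. By \eqref{backgr} and Lemma~\ref{le-coer}, the left-hand
side of \eqref{ident} is therefore at least
\[
 E_R'+c\big(\|\phi\nabla U^s\|^2+\|\phi\Lambda a\|^2+\eps^2\|Y\|^2\big)
 -C(R^{-2}+\eps^2R^{-1})\|Y\|^2 .
\]
The first two integrals on the right of \eqref{ident} are also
$O((R^{-2}+\eps^2R^{-1})\|Y\|^2)$. Since $\tau$ is odd, the third one sees only
$U^s$, and it is $O(\eps^2R\|\phi\nabla U^s\|)$. Finally,
$\eps^2R^{-1}\le\eps^4+R^{-2}$ and $E_R\lesssim\|Y\|^2+\eps^4R^2$. Young's
inequality now gives \eqref{local}, with $|I_1|+|I_2|$ in place of $\Phi_R$. The
same computation on $\Omega$ with $\phi=1$ proves \eqref{global}.

\smallskip\noindent
STEP 2: \emph{the cubic flux.} Insert $U=U^c+U^s$ in $I_1$. The term with three
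critical factors is odd, by \eqref{parity}, and its integral vanishes. Since
$|\nabla\phi^2|\lesssim\psi^3/R$, \eqref{basic} and \eqref{mixed} yield
\[
 |I_1|\lesssim R^{-1}\Big(\|\psi U^c\|_{L^\infty}
 \big(\|\psi U^c\|+\|\psi U^s\|\big)\|\psi U^s\|
 +\|\psi U^s\|\|\psi U^s\|_{4,4}^2\Big)
 \lesssim R^{-1}\big(nm^{3/2}\nu^{1/2}+mn^2\big).
\]

\smallskip\noindent
STEP 3: \emph{the force acting on $u^s$.} Let $\cR_u$, $\cR_\theta$ be the velocity
and temperature components of $\cR$. By \eqref{resid}, the pair $(u^s,p-Pa)$ solves
the Stokes system of Lemma~\ref{le-press} with
\[
 F=-\sigma u\cdot\nabla u-\sigma\partial_tu^c
 +(\rho\theta^s+\rho_c\eps^2\theta^c)e_3-\cR_u\Lambda a .
\]
Moreover $\partial_tU^c=\cC\partial_ta$, and the temperature equation gives
\begin{equation}\label{at}
 \partial_ta=\chi(D)\int_0^1\Theta\big(\Delta\theta^s+\rho u_3^s
 +\rho_c\eps^2u_3^c-\cR_\theta\Lambda a
 -u\cdot\nabla\theta^s-u^s\cdot\nabla\theta^c\big)dz .
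\end{equation}
The term $u^c\cdot\nabla\theta^c$ is absent because it is odd. In the first term
the derivatives fall on $\Theta$ and $\chi(D)$.

Write $F=F^0+F^1+F^2$, where $F^0=-\sigma u^c\cdot\nabla u^c$ and $F^2$ collects
the terms containing $u^s\cdot\nabla U^s$. By \eqref{basic}, \eqref{mixed} and
Lemma~\ref{le-mult},
\begin{equation}\label{forces}
\begin{gathered}
 \|\phi F^0\|\lesssim m^{3/2}\nu^{1/2},\qquad
 \|\phi F^1\|\lesssim n+\eps^2m+m^{1/2}\nu^{3/2},\\
 \|\phi F^2\|_{4/3,2}\lesssim\|\psi u^s\|_{4,\infty}\|\psi\nabla U^s\|\lesssim n^2 .
\end{gathered}
\end{equation}
The horizontal components of $\partial_tu^c$ and $\cR_u\Lambda a$ are odd. So $F_h$
has the same even part as $-\sigma u\cdot\nabla u_h$. A direct computation gives
\[
 u^c\cdot\nabla u_h^c=\nabla_hg-\kappa^{-4}WW''\,\Lambda a\,\nabla_ha,\qquad
 g=\tfrac12\big(\kappa^{-4}(W')^2|\nabla_ha|^2+\kappa^{-2}WW''a^2\big).
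\]
Hence $u\cdot\nabla u_h=\nabla_hg+f^1+f^2$, where $f^2=u^s\cdot\nabla u_h^s$ and,
for every $s\ge1$,
\begin{equation}\label{reynolds}
 \|\phi g\|\lesssim m^{3/2}\nu^{1/2},\qquad
 \|\phi_sf^1\|_{1,2}\lesssim m_sn_s,\qquad
 \|\phi_sf^2\|_{1,2}\lesssim n_s^2 .
\end{equation}

\smallskip\noindent
STEP 4: \emph{the pressure flux.} Multiply $(u^s,p-Pa)$ by a smooth function
$\zeta(t)\in[0,1]$ which vanishes for $t\le1$ and equals $1$ for $t\ge2$, and apply
Lemma~\ref{le-press}. The additional force $\sigma\zeta'u^s$ is supported in
$1\le t\le2$ and is bounded in $L^2(\Omega)$, uniformly in $\fam$. For $t>3$ it
contributes $o(1)$ to $I_2$. Functions of time alone do not contribute to $I_2$.

The part of $G$ generated by $\nabla_hg$ is a horizontal gradient, and
$\cT\nabla_h=\chi_0(D)$ modulo constants. We add the resulting pressure to
$\Pi_0(D)F^0+\Pi(D)*(\zeta F^0)$, and call the sum $p_0$. By \eqref{parity} and
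Lemma~\ref{le-press}(iii), $p_0$ is even. What remains of $p-Pa$ has the form
$p_1+\cT G^1+\cT G^2$, where $p_1$ comes from $F^1+F^2$ and $G^i$ from $f^i$.
Lemma~\ref{le-mult}, \eqref{forces} and \eqref{reynolds} give
\begin{gather*}
 \|\phi p_0\|\lesssim K\big(m^{3/2}\nu^{1/2}\big),\qquad
 \|\phi p_1\|\lesssim K\big(n+\eps^2m+m^{1/2}\nu^{3/2}+n^2\big),\\
 \|\phi_sG^1\|_{L^1}\lesssim K(m_sn_s),\qquad
 \|\phi_sG^2\|_{L^1}\lesssim K(n_s^2).
\end{gather*}
We pair $p_1$ with $u_h$, using $\|\psi u\|\le m$. The even functions $p_0$,
$\cT G^1$ and $\cT G^2$ are paired only with $u_h^s$, and
$\|\psi u^s\|\lesssim\min\{m,n\}$. For the last two we use Lemma~\ref{le-T} and
\[
 |\nabla\phi^2|\lesssim R^{-1}\psi\,(1+|x|/R)^{-7}.
\]
Thus $|I_2|\lesssim\Phi_R+o(1)$, as required.
\end{proof}

\section{Global attractor}\label{sec-att}

Let $D_r(x_0)=\{|x-x_0|<r\}\times(0,1)$ and $\delta=|\ln\eps|^{-1/2}$. The
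construction of the attractor rests on the following result.

\begin{theorem}\label{th-reg}
There are $\eps_0,c_0,C>0$, depending only on $\sigma$, with the following
property. Assume
\begin{equation}\label{range}
 0<\eps\le\eps_0,\qquad 1\le\ell\le\exp(c_0/\eps),\qquad \ell\le L<\infty .
\end{equation}
Then for every $B$ there is a time $t_B$, depending also on $\eps$ and $\Omega$,
such that for all $U\in\fam_B$, $t\ge t_B$ and $x_0\in\RR^2$,
\begin{equation}\label{bounds}
 \int_{D_{1/\eps}(x_0)}|U(t)|^2\le C,\qquad
 \int_{D_1(x_0)}|U(t)|^2\le C\delta,\qquad
 \|U(t)\|_{L^\infty}\le C .
\end{equation}
\end{theorem}

We prove the three bounds in turn. The first lemma goes from the size of the cell
down to the correlation length.

\begin{lemma}\label{le-descent}
If $\eps_0$ and $c_0$ are small and \eqref{range} holds, then
\begin{equation}\label{allscales}
 \av{m_s^2}{\infty}+\av{n_s^2}{\eps^{-2}}\lesssim1+\eps^2s^2
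 \qquad\text{for all }s\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Put $T=\eps^{-2}$ and
\[
 \gamma(R)^2=(\eps R)^{-2}\big(\av{m_R^2}{\infty}+\av{n_R^2}{T}\big),\qquad
 \gamma^*(R)=\sup_{s\ge R}\gamma(s).
\]
If $R\ge L$, periodicity gives $m_R^2\lesssim R^2\|U\|_\Omega^2/|\Omega|$ and
$n_R^2\lesssim R^2N_\Omega(U)^2/|\Omega|$. So \eqref{global} implies
$\gamma(R)^2\le C_1$ for $R\ge L$. Since the weights increase with the scale,
$\gamma(s)\le2\gamma(2R)$ for $R\le s\le2R$.

Let $R\ge1/\eps$ and $X=\gamma^*(R)\eps R$. Then $\av{m}{\infty}\le X$ and
$\av{\nu^2}{T}\lesssim X^2$. By H\"older's inequality,
\[
 \av{\nu}{T}\lesssim X/\eps,\qquad \av{\nu^{3/2}}{T}\lesssim X^{3/2}\eps^{-1/2}.
\]
Using \eqref{conv}, we find that the first line of $\Phi_R$ contributes at most
\[
 CR^{-1}\big(X^3\eps^{-1/2}+X^2\eps^{-1}+X^2+X^3\big)
\]
to $\av{\Phi_R}{T}$. Each of the $J+2$ terms in its second line contributes at most
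\[
 CRs^{-2}X\big(\gamma^*(R)\eps s\big)^2=C\eps\gamma^*(R)X^2 .
\]
Also $\av{R^{-2}m^2}{T}\le X^2/(\eps R)^2$. We apply Gronwall's lemma to
\eqref{local}, whose damping time is $O(T)$, and then integrate \eqref{local} over
intervals of length $T$. By $\|\phi U\|^2\lesssim E_R+\eps^4R^2$ and
\eqref{transl}, we obtain, after enlarging $C_1$,
\begin{equation}\label{recur}
 \gamma(R)^2\le C_1\Big(1+\frac{\gamma^*(R)^2}{\eps R}
 +\gamma^*(R)^3\big(\eps^{1/2}+\eps(J+2)\big)\Big).
\end{equation}

Set $\gamma_0^2=2C_1$ and $A=1+8\gamma_0^2$. By \eqref{range},
$\eps(J+2)\le2c_0+3\eps$. We choose $\eps_0$ and $c_0$ so that $\eps(J+2)\le1$ and
$8\gamma_0^3(\eps^{1/2}+\eps(J+2))\le1/2$. Suppose that $R\ge A/\eps$ and
$\gamma^*(2R)\le\gamma_0$. Then $\gamma^*(R)\le2\gamma_0$, and \eqref{recur},
applied at each scale in $[R,2R]$, improves this to $\gamma^*(R)\le\gamma_0$.
Starting from a scale $2^jA/\eps\ge L$, we reach $\gamma^*(A/\eps)\le\gamma_0$.
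This proves \eqref{allscales} for $s\ge A/\eps$. For smaller $s$ it follows from
the monotonicity of the weights.
\end{proof}

A region of diameter $1/\eps$ thus carries a bounded amount of energy. We now show
that only a small part of it can be found in a much smaller region.

\begin{lemma}\label{le-small}
Under the assumptions of Lemma~\ref{le-descent},
\[
 \av{m_s^2}{\infty}+\av{n_s^2}{1}\lesssim\delta
 \qquad\text{for }1\le s\le\eps^{-1/4}.
\]
\end{lemma}

\begin{proof}
A star marks the quantities at scale $1/\eps$. Let $R$ be a power of $2$ in
$[\eps^{-1/4},\eps^{-1/2}]$. We have $\psi_R\le(\psi_R+\eps^2R^2)\psi_*$. Apply the
second inequality of Lemma~\ref{le-agmon} to $\psi_*\partial^\alpha a$, and use
\eqref{ampl} and \eqref{basic}. This gives
\[
 m_R^2\lesssim\|\psi_*U^s\|^2+\|\psi_RU^c\|^2
 \lesssim m_*n_*+Rm_*\nu_*+\eps^4R^4m_*^2\lesssim Rm_*\nu_* .
\]
As $m_R\le m_*$ and $n_R\le n_*$, it follows that
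\begin{equation}\label{critical}
 R^{-2}m_R^2+R^{-1}m_RKn_R\lesssim R^{-1}m_*\big(Kn_*+\eps m_*\big).
\end{equation}

Let $\Phi_R'=\Phi_R-R^{-1}m_RKn_R$. By \eqref{allscales},
$\av{m_R}{\infty}+\av{\nu_R^2}{R^2}\lesssim1$. Hence $\av{\nu_R}{R^2}\lesssim R$
and $\av{\nu_R^{3/2}}{R^2}\lesssim R^{1/2}$. Therefore
\[
 \av{\eps^4R^2+\Phi_R'}{R^2}\lesssim\eps^4R^4+R^{-1/2}+\eps^2R
 +R\sum_{s\in\cS_R}\big(s^{-2}+\eps^2\big)\lesssim R^{-1/2}+\eps R .
\]
Here we used $\sum_{s\in\cS_R}s^{-2}\lesssim R^{-2}\ln R$ and $\eps(J+2)\le1$.
There are finitely many admissible $R$. So, by \eqref{critical}, for all large $t$,
all $U\in\fam$ and all these $R$, the integral over $(t-R^2,t)$ of the right-hand
side of \eqref{local} is at most
\begin{equation}\label{HR}
 C\big(h(R)+\eps^{1/8}\big),\qquad h(R)=\frac1R\int_{t-R^2}^tKn_* .
\end{equation}
Hardy's inequality, \eqref{conv} and \eqref{allscales} give, for large $t$,
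\[
 \sum_Rh(R)^2\lesssim\int_0^{4/\eps}\Big(\frac1r\int_{t-r}^tKn_*\Big)^2dr
 \le4\int_{t-4/\eps}^t(Kn_*)^2\lesssim1 .
\]
The sum has at least $c|\ln\eps|$ terms. Hence $h(R)\lesssim\delta$ for some $R$,
which depends on $U$ and $t$.

For this $R$, the bound \eqref{HR} also controls
$R^{-2}\int_{t-R^2}^tm_R^2$. So $E_R\lesssim\delta$ on a subset of $(t-R^2,t-1)$ of
positive measure. Integrating \eqref{local} from such a time, we get
\[
 \|\phi_RU(t)\|^2+\int_{t-1}^t\big(\|\phi_R\nabla U^s\|^2+\|\phi_R\Lambda a\|^2\big)
 \lesssim\delta .
\]
We may replace $\phi_R$ by the smaller weight $\phi_s$, which does not depend on
$U$ or $t$. The lemma then follows from \eqref{transl}.
\end{proof}

We shall use the one-scale regularity criterion for the Navier--Stokes system with
a force. It is due to Caffarelli, Kohn and Nirenberg \cite{CKN} and Ladyzhenskaya
and Seregin \cite{LS} in the interior, and to Seregin \cite{Se} at a flat boundary;
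see also \cite[Section~2]{GKT}. The last three papers allow forces in Morrey spaces
containing $L^{10/3}$, and their decay estimates give a uniform bound. After a
covering and a rescaling which removes $\sigma$, the criterion reads as follows.

\begin{theorem}\label{th-ckn}
There are $\delta_*,C_*>0$, depending only on $\sigma$, with the following
property. Let $(u,p)$ be a suitable weak solution of
$\sigma(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p=f$, $\dive u=0$, in
$D_1(0)\times(-1,0)$, with $u=0$ on the plates. If
\[
 \int_{-1}^0\int_{D_1(0)}\big(|u|^3+|p|^{3/2}+|f|^{10/3}\big)\le\delta_*,
\]
then $|u|\le C_*$ in $D_{1/2}(0)\times(-1/4,0)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th-reg}]
The first two bounds in \eqref{bounds} follow from Lemmas~\ref{le-descent} and
\ref{le-small}. Put $d_s=\|\psi_s\nabla U\|$, so that
$m_s\lesssim d_s\lesssim m_s+n_s$, and let
$e_s=\av{m_s^2}{\infty}+\av{d_s^2}{1}$. The same lemmas give
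\begin{equation}\label{es}
 e_1\lesssim\delta,\qquad
 \sum_{s\in\cS_1}s^{-2}e_s\lesssim\delta+\eps^{1/2}+\eps^2(J+2)\lesssim\delta .
\end{equation}
By interpolation, the norm of $U$ in $L^{10/3}(D_1(0)\times(t-1,t))$ is
$O(\delta^{1/2})$ for large $t$.

To estimate the pressure, we apply Lemma~\ref{le-press} to $(u,p)$ itself, with
$F=\rho\theta e_3-\sigma\dive(u\otimes u)$ and the same cutoff in time as before.
Up to a function of time and a term which tends to zero,
$p=p_\theta+p'+p''+\cT G$. Here $p_\theta$ comes from the buoyancy, while $p'$ and
$p''$ are the first two terms of \eqref{repr} for the inertial force. By
Lemma~\ref{le-mult} and \eqref{mixed},
\begin{align*}
 \|\phi_1p_\theta\|&\lesssim Km_1,\\
 \|\phi_1p'\|_{3/2,2}&\lesssim\|\psi_1u\|_{3,4}^2\lesssim m_1^{5/6}d_1^{7/6},\\
 \|\phi_1p''\|_{3/2,2}&\lesssim K_0*\|\phi_1u\cdot\nabla u\|_{12/11,2}
 \le K_0*\big(\|\psi_1u\|_{12/5,\infty}d_1\big)
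 \lesssim K_0*\big(m_1^{1/3}d_1^{5/3}\big),\\
 \|\phi_sG\|_{L^1}&\lesssim m_s^2+K_0*\big(\|\psi_su\|_{2,\infty}d_s\big)
 \lesssim m_s^2+K_0*\big(m_s^{1/3}d_s^{5/3}\big).
\end{align*}
In the last line we used
$\int_0^1u\cdot\nabla u_h\,dz=\dive_h\int_0^1u_h\otimes u_h\,dz$. Now combine the
third inequality in \eqref{conv}, Lemma~\ref{le-T} with $R=1$, and \eqref{es}.
After subtracting a function of time, the norm of $p$ in
$L^{3/2}(D_1(0)\times(t-1,t))$ is $O(\delta^{1/2})$ for large $t$, uniformly in
$\fam$.

If $\eps_0$ is small, Theorem~\ref{th-ckn} applies with $f=\rho\theta e_3$. By
translation invariance, $|u|\le C_*$ everywhere for large $t$. Then $\theta$ solves
a linear parabolic equation with bounded drift, bounded source and zero boundary
values. The local maximum estimate for such equations, together with the second
bound in \eqref{bounds}, gives $|\theta|\le C$.
\end{proof}

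\begin{remark}\label{rem-width}
The upper bound on $\ell$ is used only to control the number of terms in
Lemma~\ref{le-T}. The operator $\nabla\cT$ is a singular integral, and it is not
bounded on $L^\infty$ uniformly in $\ell$. Physically, it describes the large-scale
mean flow, whose role near onset was pointed out by Siggia and Zippelius \cite{SZ}.
We do not know whether \eqref{bounds} remains true for larger widths.
\end{remark}

\begin{theorem}\label{th-att}
Assume \eqref{range}. There is a compact set $\atr\subset H$, bounded in
$H^j(\Omega)^4$ for every $j$, with the following properties. The solutions
starting in $\atr$ are smooth and unique. They define a semigroup $S(t)$ with
$S(t)\atr=\atr$, and they satisfy \eqref{bounds} at all times. For every $B$,
\begin{equation}\label{attract}
 \lim_{t\to\infty}\,\sup_{U\in\fam_B}\dist_H\big(U(t),\atr\big)=0 .
\end{equation}
\end{theorem}

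\begin{proof}
For $t>t_B$ the solutions are bounded, hence strong. Test \eqref{eq} with the
Stokes operator applied to $u$, and with $-\Delta\theta$. Since $|u|\le C$, the
derivative of $\sigma\|\nabla u\|_\Omega^2+\|\nabla\theta\|_\Omega^2$ is at most
$C\|\nabla U\|_\Omega^2$. The uniform Gronwall lemma and the usual bootstrap bound
$U(t)$ in each $H^j$ for $t\ge t_B+1$, by constants which depend on $\Omega$ but
not on $B$.

Let $B_0$ exceed the bound on $\|U(t)\|_H$ given by \eqref{bounds}. Let
$\mathcal B$ be the closure in $H$ of the set of all $U(t)$ with $U\in\fam_{B_0}$
and $t\ge t_{B_0}+1$. Then $\mathcal B$ is compact, and each of its points is the
initial value of a smooth solution which stays in $\mathcal B$. By weak-strong
uniqueness and the energy estimate for differences, these solutions define a
continuous semigroup on $\mathcal B$. Every family $\fam_B$ enters $\mathcal B$ in
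a uniform time. So $\atr=\bigcap_{t\ge0}S(t)\mathcal B$ has the stated properties.
\end{proof}

\section{Dimension estimates}\label{sec-dim}

We now estimate the Hausdorff and fractal dimensions of $\atr$ in $H$. The unstable
wave vectors of the conducting state fill an annulus of width comparable to $\eps$,
which contains about $\eps|\Omega|$ points of the dual lattice. Our main result is
that this number gives the size of the whole attractor.

\begin{theorem}\label{th-main}
There are $\eps_0,c_0,C_0,c,C>0$, depending only on the Prandtl number, such that,
if $0<\eps\le\eps_0$, $C_0/\eps\le\ell\le\exp(c_0/\eps)$ and $L\ge\ell$, then
\begin{equation}\label{main}
 c\,\eps L\ell\le\dim_H\atr\le\dim_F\atr\le C\,\eps L\ell .
\end{equation}
\end{theorem}

We assume the hypotheses of the theorem, with $C_0\ge1$, until the end of the
paper. All integrals and scalar products are now taken over $\Omega$. For a
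quantity $f$ evaluated along the solutions on $\atr$, we write
\[
 \overline f=\limsup_{t\to\infty}\,\sup_{U(0)\in\atr}\frac1t\int_0^tf .
\]
By \eqref{global} and invariance,
\begin{equation}\label{means}
 \sup_{U\in\atr}\|U\|_\Omega^2\lesssim\eps^2|\Omega|,\qquad
 \overline{N_\Omega(U)^2}\lesssim\eps^4|\Omega| .
\end{equation}
The linearized equations will be controlled by the potential
\[
 \cV(x,t)=\eps^2+\int_0^1\big(|U|^2+|U^s|\big)dz .
\]

\begin{lemma}\label{le-pot}
We have $\overline{\|\cV\|_\Omega^2}\lesssim\eps^4|\Omega|$.
\end{lemma}

\begin{proof}
Multipliers in $C_c^\infty$ are bounded on every $L^q(\Omega)$, uniformly in
$\Omega$. By \eqref{bounds}, $U$, $U^s$ and the derivatives of $a$ are therefore
bounded, and
\[
 \|\cV\|_\Omega^2\lesssim\eps^4|\Omega|+N_\Omega(U)^2+\int a^4 .
\]
By \eqref{means}, it remains to estimate the last term.

The functions $W$ and $\Theta$ are analytic, nonzero, and vanish at $z=0$. So the
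odd functions $W'\Theta$ and $W\Theta'$ have the same strict sign for small $z>0$.
Hence there is an odd $h\in C_c^\infty(0,1)$ with
\[
 \alpha=\kappa^{-2}\int_0^1hW'\Theta\,dz>0,\qquad \beta=\int_0^1hW\Theta'\,dz>0 .
\]
Put $g=\alpha|\nabla_ha|^2+\beta a^2$ and
$\vartheta=\int_0^1h\theta\,dz=\int_0^1h\theta^s\,dz$. We have
\[
 u\cdot\nabla\theta=\kappa^{-2}W'\Theta|\nabla_ha|^2+W\Theta'a^2
 -\kappa^{-2}W\Theta'a\Lambda a+u\cdot\nabla\theta^s+u^s\cdot\nabla\theta^c .
\]
Multiply the temperature equation by $h$ and integrate in $z$. The linear terms
see only $U^s$. We obtain
\[
 g=-\partial_t\vartheta+\Delta_h\vartheta+r,\qquad
 \|r\|_\Omega+\|\vartheta\|_\Omega\lesssim N_\Omega(U).
\]
The spectrum of $g$ lies in a fixed ball, so
$\|\Delta_hg\|_\Omega\lesssim\|g\|_\Omega$. By \eqref{at},
\[
 \|\partial_tg\|_\Omega\lesssim\|\partial_ta\|_\Omega
 \lesssim N_\Omega(U)+\eps^2\|U\|_\Omega .
\]
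Taking the scalar product with $g$, we get
\[
 \frac12\|g\|_\Omega^2+\frac{d}{dt}(\vartheta,g)
 \lesssim N_\Omega(U)^2+\eps^4\|U\|_\Omega^2 .
\]
We average in time, and use \eqref{means} and $g\ge\beta a^2$.
\end{proof}

Next we need an inequality of Lieb--Thirring type for a kinetic energy which
vanishes on a circle. The use of such inequalities in dimension estimates goes back
to \cite{Ru,Li}. Our proof follows the method of Rumin \cite{Rum}.

\begin{lemma}\label{le-LT}
Let $Y_1,\dots,Y_d\in H\cap H^1_0(\Omega)^4$ be orthonormal in $H$, and let
$\varrho=\sum_j\sum_{|\alpha|\le3}|\partial^\alpha a[Y_j]|^2$. Then
\[
 \int\varrho^3\lesssim\sum_jN_\Omega(Y_j)^2+\eps^3|\Omega| .
\]
\end{lemma}

\begin{proof}
Fix $\alpha$, and put $b_j=\partial^\alpha a[Y_j]$ and
$\varrho_\alpha=\sum_j|b_j|^2$. Let $b_j^s$ be the part of $b_j$ with wave vectors
in $\{||k|^2-\kappa^2|\le s\}$. The cells of the dual lattice have area
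$4\pi^2/|\Omega|$ and diameter $O(\eps)$. So for $s\ge\eps$ this set contains at
most $Cs|\Omega|$ lattice points. By Bessel's inequality,
$\sum_j|b_j^s(x)|^2\le C_2s$ for all $x$ and all $s\ge\eps$. Therefore
\[
 \sum_j\|\Lambda b_j\|_\Omega^2=\int\!\!\int_0^\infty2s\sum_j|b_j-b_j^s|^2\,ds
 \ge\int\!\!\int_\eps^\infty2s\big(\sqrt{\varrho_\alpha}-\sqrt{C_2s}\big)_+^2\,ds
 \ge c\int_{\{\varrho_\alpha\ge8C_2\eps\}}\varrho_\alpha^3 .
\]
Since $\|\Lambda b_j\|_\Omega\lesssim N_\Omega(Y_j)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
1. Let $\mathcal L_U$ be the linearization of \eqref{eq} at $U\in\atr$. For
$Y=(y,\eta)$ in its domain, an integration by parts gives
\[
 (\mathcal L_UY,Y)_H=-Q(Y)+2\rho_c\eps^2(y_3,\eta)+(y\cdot\nabla Y,U)_H ,
\]
where the last product has weight $\sigma$ on the velocity components. In that
term we split $Y=Y^c+Y^s$. By \eqref{bounds}, the $L^3$ norm of $U$ on each unit
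cube is $O(\delta^{1/3})$. Sobolev's inequality on each cube then gives
\[
 |(y^s\cdot\nabla Y^s,U)_H|\lesssim\delta^{1/3}N_\Omega(Y)^2 .
\]
The two mixed terms are bounded by
\[
 CN_\Omega(Y)\Big(\int|U|^2\big(|Y^c|^2+|\nabla Y^c|^2\big)\Big)^{1/2}.
\]
By \eqref{parity}, $(y^c\cdot\nabla Y^c,U^c)_H=0$. So the remaining term is at most
$C\int|U^s||Y^c||\nabla Y^c|$. For small $\eps_0$, Lemma~\ref{le-coer} yields
\[
 (\mathcal L_UY,Y)_H+\eps^2\|Y\|_H^2\le-cN_\Omega(Y)^2
 +C\int\cV\sum_{|\alpha|\le3}|\partial^\alpha a[Y]|^2 .
\]

2. Sum this over an orthonormal family $Y_1,\dots,Y_d$. By Young's inequality and
Lemma~\ref{le-LT},
\[
 \sum_{j=1}^d(\mathcal L_UY_j,Y_j)_H\le-\eps^2d+C\int\cV^{3/2}+C\eps^3|\Omega| .
\]
Let $q_d$ be the time average, in the above sense, of the supremum of the left-hand
side over all orthonormal families. Lemma~\ref{le-pot} and H\"older's inequality
give
\begin{equation}\label{qd}
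 q_d\le-\eps^2d+C_3\eps^3|\Omega|\qquad\text{for all }d\ge1 .
\end{equation}
Since $\atr$ is bounded in $H^2$, the maps $S(t)$ are uniformly differentiable on
$\atr$, by the usual energy estimates. The theorem of Constantin, Foias and Temam
(\cite{CFT}; \cite[Chapter~V, Section~3]{Te}) states that, if $q_d<0$, then
\[
 \dim_F\atr\le d\,\max_{1\le j\le d}\big(1+(q_j)_+/|q_d|\big).
\]
For $d=\lceil2C_3\eps|\Omega|\rceil$, \eqref{qd} shows that the right-hand side is
at most $2d$. As $\eps|\Omega|\ge1$, this is the upper bound in \eqref{main}.

3. For the lower bound, consider the modes $Y=\cC e^{ik\cdot x}$. The quantity
$Q(Y)/|\Omega|$ is a smooth nonnegative function of $|k|$ which vanishes at
$\kappa$. Hence, for $|k|$ near $\kappa$,
\[
 \frac{Q_\rho(Y)}{|\Omega|}\le C(|k|-\kappa)^2
 -2\rho_c\eps^2\frac{|k|^2}{\kappa^2}\int_0^1W\Theta\,dz .
\]
This is negative when $||k|-\kappa|\le c_1\eps$, for a small $c_1>0$. If $C_0$ is
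large, this annulus contains at least $c\eps|\Omega|$ points of the dual lattice.
So the self-adjoint operator $\mathcal L_0$ has at least $c\eps|\Omega|$ positive
eigenvalues, counted with multiplicity.

By the unstable manifold theorem (see \cite[Chapter~5]{BV}; hyperbolicity is not
required), there is a graph over a ball of the corresponding eigenspace, each point
of which lies on a strong solution tending to $0$ as $t\to-\infty$. By weak-strong
uniqueness, each such point equals $U(t)$ for some $U\in\fam_1$ and arbitrarily
large $t$. By \eqref{attract}, it belongs to $\atr$. The orthogonal projection of
$\atr$ onto the eigenspace therefore contains a ball, and
$\dim_H\atr\ge c\eps|\Omega|$.
\end{proof}

\begin{remark}
Estimate \eqref{qd} also bounds the sum of the positive Lyapunov exponents of every
invariant measure by $C_3\eps^3|\Omega|$. This sum is the quantity whose behaviour
in large volumes was studied in \cite{Ru}.
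\end{remark}

\begin{thebibliography}{99}

\bibitem{AH}
S.~Agmon and L.~H\"ormander, {\sl Asymptotic properties of solutions of
differential equations with simple characteristics}, J.\ Analyse Math., {\bf 30}
(1976), 1--38.

\bibitem{BV}
A.V.~Babin and M.I.~Vishik, ``Attractors of Evolution Equations'', North-Holland,
Amsterdam, 1992.

\bibitem{BS}
B.~Birnir and N.~Svanstedt, {\sl Existence and homogenization of the
Rayleigh--B\'enard problem}, J.\ Nonlinear Math.\ Phys., {\bf 7} (2000), 136--169.

\bibitem{CKN}
L.~Caffarelli, R.~Kohn, and L.~Nirenberg, {\sl Partial regularity of suitable weak
solutions of the Navier--Stokes equations}, Comm.\ Pure Appl.\ Math., {\bf 35}
(1982), 771--831.

\bibitem{Ch}
S.~Chandrasekhar, ``Hydrodynamic and Hydromagnetic Stability'', Clarendon Press,
Oxford, 1961.

\bibitem{CFT}
P.~Constantin, C.~Foias, and R.~Temam, {\sl Attractors representing turbulent
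flows}, Mem.\ Amer.\ Math.\ Soc., {\bf 53} (1985), no.~314.

\bibitem{DC}
C.R.~Doering and P.~Constantin, {\sl Variational bounds on energy dissipation in
incompressible flows. III. Convection}, Phys.\ Rev.\ E, {\bf 53} (1996),
5957--5981.

\bibitem{EMPE}
D.A.~Egolf, I.V.~Melnikov, W.~Pesch, and R.E.~Ecke, {\sl Mechanisms of extensive
spatiotemporal chaos in Rayleigh--B\'enard convection}, Nature, {\bf 404} (2000),
733--736.

\bibitem{FMT}
C.~Foias, O.~Manley, and R.~Temam, {\sl Attractors for the B\'enard problem:
existence and physical bounds on their fractal dimension}, Nonlinear Anal.,
{\bf 11} (1987), 939--967.

\bibitem{GS}
Y.~Giga and H.~Sohr, {\sl Abstract $L^p$ estimates for the Cauchy problem with
applications to the Navier--Stokes equations in exterior domains}, J.\ Funct.\
Anal., {\bf 102} (1991), 72--94.

\bibitem{GPS}
M.~Grasselli, D.~Pra\v z\'ak, and G.~Schimperna, {\sl Attractors for nonlinear
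reaction-diffusion systems in unbounded domains via the method of short
trajectories}, J.\ Differential Equations, {\bf 249} (2010), 2287--2315.

\bibitem{GKT}
S.~Gustafson, K.~Kang, and T.-P.~Tsai, {\sl Regularity criteria for suitable weak
solutions of the Navier--Stokes equations near the boundary}, J.\ Differential
Equations, {\bf 226} (2006), 594--618.

\bibitem{LS}
O.A.~Ladyzhenskaya and G.A.~Seregin, {\sl On partial regularity of suitable weak
solutions to the three-dimensional Navier--Stokes equations}, J.\ Math.\ Fluid
Mech., {\bf 1} (1999), 356--387.

\bibitem{Li}
E.H.~Lieb, {\sl On characteristic exponents in turbulence}, Comm.\ Math.\ Phys.,
{\bf 92} (1984), 473--480.

\bibitem{MW}
T.~Ma and S.~Wang, {\sl Dynamic bifurcation and stability in the Rayleigh--B\'enard
convection}, Commun.\ Math.\ Sci., {\bf 2} (2004), 159--183.

\bibitem{MS}
A.~Mielke and G.~Schneider, {\sl Attractors for modulation equations on unbounded
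domains: existence and comparison}, Nonlinearity, {\bf 8} (1995), 743--768.

\bibitem{PEFC}
M.R.~Paul, M.I.~Einarsson, P.F.~Fischer, and M.C.~Cross, {\sl Extensive chaos in
Rayleigh--B\'enard convection}, Phys.\ Rev.\ E, {\bf 75} (2007), 045203.

\bibitem{Ru}
D.~Ruelle, {\sl Large volume limit of the distribution of characteristic exponents
in turbulence}, Comm.\ Math.\ Phys., {\bf 87} (1982), 287--302.

\bibitem{Rum}
M.~Rumin, {\sl Balanced distribution-energy inequalities and related entropy
bounds}, Duke Math.\ J., {\bf 160} (2011), 567--597.

\bibitem{Sch}
G.~Schneider, {\sl Global existence results for pattern forming processes on
infinite cylindrical domains: applications to 3D Navier--Stokes problems},
J.\ Math.\ Pures Appl., {\bf 78} (1999), 265--312.

\bibitem{Se}
G.A.~Seregin, {\sl Local regularity of suitable weak solutions to the
Navier--Stokes equations near the boundary}, J.\ Math.\ Fluid Mech., {\bf 4}
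(2002), 1--29.

\bibitem{SZ}
E.D.~Siggia and A.~Zippelius, {\sl Pattern selection in Rayleigh--B\'enard
convection near threshold}, Phys.\ Rev.\ Lett., {\bf 47} (1981), 835--838.

\bibitem{Te}
R.~Temam, ``Infinite-Dimensional Dynamical Systems in Mechanics and Physics'',
2nd ed., Springer, New York, 1997.

\bibitem{Wa}
X.~Wang, {\sl Asymptotic behavior of the global attractors to the Boussinesq system
for Rayleigh--B\'enard convection at large Prandtl number}, Comm.\ Pure Appl.\
Math., {\bf 60} (2007), 1293--1318.

\bibitem{Ze07}
S.~Zelik, {\sl Spatially nondecaying solutions of the 2D Navier--Stokes equation in
a strip}, Glasg.\ Math.\ J., {\bf 49} (2007), 525--588.

\bibitem{Ze08}
S.~Zelik, {\sl Weak spatially nondecaying solutions of 3D Navier--Stokes equations
in cylindrical domains}, in ``Instability in Models Connected with Fluid Flows
II'', Springer, New York, 2008, 255--327.

\end{thebibliography}
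\end{document}
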